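\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\BPL}{B\mathrm{PL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\bs}{\mathbin{\natural}}
\newcommand{\wt}{\widetilde}
\newcommand{\EE}{\mathbb E_8}
\DeclareMathOperator{\CS}{cs}

\title[The homeomorphism problem for finite fundamental groups]{The Homeomorphism Problem for $4$-Manifolds with Finite Fundamental Group is Decidable}
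\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an algorithm that decides whether two triangulated closed $4$-manifolds with finite fundamental groups are homeomorphic. The groups are not fixed in advance, and the manifolds need not be orientable. The algorithm also decides whether some homeomorphism carries given classes in $\pi_2$ to given classes, and it extends to topological $4$-manifolds that have no triangulation. No classification of these manifolds is used. Instead, we compute finitely many PL homeomorphisms between stabilisations which account for all homeomorphisms, and we reduce the removal of the extra summands to a membership problem in a virtually abelian quotient of an arithmetic group.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The \emph{homeomorphism problem} for a class of manifolds asks for an algorithm that takes two members of the class and decides whether they are homeomorphic. Such algorithms exist for surfaces and for closed oriented $3$-manifolds \cite{Kuperberg}. Markov \cite{Markov} showed that there is none for closed $4$-manifolds.

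Markov's theorem has been sharpened by fixing one of the two manifolds and making it small. Gordon \cite{Gordon} and Tancer \cite{Tancer} proved that connected sums of twelve and of nine copies of $S^2\times S^2$ cannot be recognised, and Kegel--Li--Ren \cite{KLR} lowered the number to seven. Burke \cite{Burke} proved that PL recognition of $Z\cs_2(S^2\times S^2)$ is PSPACE-hard for every closed connected PL $4$-manifold $Z$. In all of these results the difficulty is carried by an infinite fundamental group. In Burke's reduction, for example, the group of every no-instance contains Thompson's group $F$. This raises the question of whether any obstruction to an algorithm remains when the groups are finite.

Nabutovsky--Weinberger \cite{NW} solved the homeomorphism problem for simply connected manifolds of dimension at least five. In dimension four, Bastl et al.\ \cite{Bastl} solved it for simply connected manifolds, using Freedman's classification \cite{Freedman}. They also decided stable diffeomorphism of oriented $4$-manifolds for several classes of groups, including finite groups with cyclic Sylow $2$-subgroup. Homeomorphism classifications are available for a few finite groups, notably cyclic groups in the orientable case \cite{HK93b} and the group of order two in the non-orientable case \cite{HKT}. For a general finite group we know of no classification, even up to homotopy equivalence.

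\begin{remark}
Hambleton--Kreck proved that there are only finitely many closed oriented $4$-manifolds with a given finite fundamental group and Euler characteristic \cite{HK88}, and that one $S^2\times S^2$ summand suffices for cancellation \cite{HK93a}. These results do not say how to tell apart the finitely many manifolds that become homeomorphic after stabilisation. That is the main difficulty in the problem.
\end{remark}

Our main result is that the homeomorphism problem is decidable for closed $4$-manifolds with finite fundamental group. A single algorithm works for all finite groups, with no hypothesis on orientability or spin structures. As far as we know, this was open even for a general fixed finite group.

Write $X_k$ for $X\cs_k(S^2\times S^2)$. We define a group $E$ of \emph{elementary} isometries of $\pi_2(X_k)$, all of which are induced by homeomorphisms. The proof then has three parts. First, we show that for $k>16|\pi_1(X)|$ no new elementary isometries appear on further stabilisation, and that the orbit problem for $E$ is decidable. Second, we show that a PL homeomorphism $X_k\to Y_k$ acts on $\pi_2$, modulo $E$, in a way determined by a bordism class. These classes form a finite set which can be computed as a cohomotopy set, so a search for one representative of each class terminates. Third, we correct an arbitrary homeomorphism to a stably PL one by sliding an $E_8$ manifold around a loop. Together these reduce the existence of a homeomorphism $X\to Y$ to finitely many orbit problems.

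Several of the ideas are borrowed. The combination of surgery with algorithms for arithmetic groups is due to Nabutovsky--Weinberger \cite{NW}. Section~\ref{sec:cobordisms} is a version of Kreck's modified surgery \cite{Kreck99}, and the use of elementary isometries for cancellation goes back to \cite{CS71,HK93a}. Proposition~\ref{prop:stability} is an instance of injective stability for unitary $K_1$ (compare \cite{BPT}), which we prove with the complex of hyperbolic planes used in \cite{GRW,Friedrich}. The sliding of $E_8$ summands comes from \cite{Kreck84}.

\begin{remark}
Finiteness of the fundamental groups is a promise on the input. It can be verified when it holds, but it cannot be decided. Our theorem therefore does not recognise any manifold among all triangulated $4$-manifolds. Nor does it decide PL homeomorphism.
\end{remark}

\subsection*{Organisation of the paper}
Section~\ref{sec:prelim} collects conventions and quoted results, and Section~\ref{sec:statements} contains the precise statements. Sections~\ref{sec:elementary} and~\ref{sec:arithmetic} study the group $E$ and solve its orbit problem. Sections~\ref{sec:cobordisms} and~\ref{sec:list} produce the finite list of stable PL homeomorphisms, and Section~\ref{sec:slides} treats homeomorphisms that are not stably PL. The main theorem is proved in Section~\ref{sec:proof}. Section~\ref{sec:remarks} discusses the limits of the method.

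\section{Preliminaries}
\label{sec:prelim}

\subsection*{Manifolds and homeomorphisms}
Every $4$-manifold $N$ below is closed and connected, and has finite fundamental group. It comes with a universal cover $\wt N$, an orientation of $\wt N$, and a small base ball in $\wt N$. We write $\pi$ for the deck group and $w\colon\pi\to\{\pm1\}$ for the orientation character. A \emph{lifted homeomorphism} $f\colon N\to N'$ is a homeomorphism together with an orientation-preserving lift to the universal covers. It induces an isomorphism of deck groups and an isomorphism $f_*\colon\pi_2(N)\to\pi_2(N')$. Every homeomorphism can be lifted in this sense, after reversing the orientation of $\wt N'$ if necessary.

Connected sums with simply connected oriented manifolds are formed at the base ball, and we put $N_k=N\cs_k(S^2\times S^2)$. A lifted homeomorphism $f$ can be isotoped to respect the base balls, so it has \emph{stabilisations} $f\cs\id\colon N_k\to N'_k$, inducing $f_*\oplus\id$. We keep the same name for a map and its stabilisations.

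A \emph{triangulated} manifold is a PL manifold given as a finite simplicial complex. PL homeomorphisms and PL embeddings can be enumerated, up to isotopy, as simplicial maps between rational subdivisions. Hence any such map that is known to exist can be found by a search.

\subsection*{Intersection forms}
Let $\Lambda=\Z\pi$, with the involution $\bar g=w(g)g^{-1}$. The group $\pi_2(N)=H_2(\wt N)$ is free abelian and carries the unimodular intersection form $x\cdot y$. We use the Hermitian form and the reduced self-intersection number
\[
\lambda(x,y)=\sum_{g\in\pi}w(g)(x\cdot gy)\,g\in\Lambda,
\qquad
\wt\mu(x)\in\Lambda/\bigl(\{r-\bar r:r\in\Lambda\}+\Z\bigr);
\]
see \cite[\S1.7]{FQ} and \cite{PRT}. They satisfy $\wt\mu(x+y)=\wt\mu(x)+\wt\mu(y)+\lambda(x,y)$. If $x\cdot x$ is even, then $\wt\mu(x)$ has a representative $\mu\in\Lambda$ with $\lambda(x,x)=\mu+\bar\mu$. The target of $\wt\mu$ is a sum of copies of $\Z$ and $\Z/2$, and $\lambda(x,x)$ determines $\wt\mu(x)$ modulo torsion.

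Let $\Gamma^+(N)$ be the group of $\Lambda$-linear automorphisms of $\pi_2(N)$ that preserve $\lambda$, and let $\Gamma(N)$ be the subgroup that also preserves $\wt\mu$. For $\gamma\in\Gamma^+(N)$, the difference $\wt\mu\circ\gamma-\wt\mu$ is an additive map to the torsion subgroup. So $\Gamma(N)$ has index at most $2^{n|\pi|}$ in $\Gamma^+(N)$, where $n$ is the rank of $\pi_2(N)$, and membership can be checked on a $\Z$-basis.

All of these data can be computed from a triangulation. Coset enumeration gives $\pi$ and $\wt N$, cup products give $\lambda$, and $\wt\mu$ is found by counting the double points of immersed spheres representing a basis.

A \emph{hyperbolic pair} is a pair $(a,b)$ in $\pi_2(N)$ with
\[
\lambda(a,b)=1,\qquad\lambda(a,a)=\lambda(b,b)=0,\qquad\wt\mu(a)=\wt\mu(b)=0.
\]
A \emph{frame} is a finite sequence of mutually orthogonal hyperbolic pairs. The summands of $N_k$ give the \emph{standard frame} $s_k=(a_i,b_i)_{i\le k}$, whose orthogonal complement is $\pi_2(N)$.

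\subsection*{Standard cobordisms}
Put $T_k(N)=(N\times I)\bs_k(S^2\times D^3)$. This is a cobordism from $N$ to $N_k$, in which the spheres $b_i$ bound balls. For a homeomorphism $f\colon X_k\to Y_k$, put
\[
W_f=T_k(X)\cup_fT_k(Y).
\]
This is a cobordism from $X$ to $Y$. Stabilising $f$ replaces $W_f$ by $W_f\cs(S^2\times S^3)$.

\subsection*{Results from $4$-manifold topology}
Finite groups are good in the sense of Freedman--Quinn, so the following hold.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} Every frame of length $k$ in $\pi_2(N)$ is the image of the standard frame under a lifted homeomorphism $U_k\to N$, for some topological $4$-manifold $U$ \cite[\S2.1]{PRT}.
\item\label{T2} Every topological $s$-cobordism between closed $4$-manifolds with finite fundamental group is a product \cite[Theorem~7.1A]{FQ}.
\item\label{T3} Every isometry between the even intersection forms of two closed oriented simply connected $4$-manifolds is induced by a homeomorphism \cite[Theorem~10.1]{FQ}.
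\end{enumerate}
We write $\EE$ for the closed simply connected manifold with form $E_8$. Its Kirby--Siebenmann invariant is nonzero.

\subsection*{Known algorithms}
We use three algorithms as black boxes.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} The homotopy groups of a finite simply connected simplicial complex can be computed \cite{Brown}.
\item\label{A2} If $K$ is a finite simplicial complex with $\dim K\le2d-2$, then the abelian group $[K,S^d]$ can be computed, as can the class of any given simplicial map \cite{CKMSVW}.
\item\label{A3} Let $G\le\GL_n$ be defined by given rational polynomial equations. Let $\Gamma\le G(\Z)$ be a subgroup with decidable membership and a given finite bound on its index. Then one can compute a finite generating set of $\Gamma$. One can also decide whether some element of $\Gamma$ takes one given tuple of vectors in $\Z^n$ to another, and find such an element \cite[Algorithms~A and~B]{GS}.
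\end{enumerate}

\section{Main statements}
\label{sec:statements}

\begin{theorem}
\label{thm:main}
There is an algorithm that takes two triangulated closed connected $4$-manifolds $X$ and $Y$ with finite fundamental groups, and decides whether they are homeomorphic.

More precisely, given orientations of $\wt X$ and $\wt Y$ and classes $x_1,\dots,x_r\in\pi_2(X)$ and $y_1,\dots,y_r\in\pi_2(Y)$, the algorithm decides whether there is a lifted homeomorphism $\phi\colon X\to Y$ with $\phi_*(x_i)=y_i$ for all $i$.
\end{theorem}

A topological $4$-manifold need not have a triangulation, but it can still be specified by finite data. Let $S$ be either $\cs_k(S^2\times S^2)$ or $\EE\cs_k(S^2\times S^2)$, with a fixed standard basis of $H_2(S)$. A \emph{description} of a topological $4$-manifold $X$ consists of a triangulated manifold $N$ and the image of this basis under some lifted homeomorphism $X\cs S\to N$. Every $X$ has a description, because a $4$-manifold with vanishing Kirby--Siebenmann invariant is stably smoothable \cite[\S8.6]{FQ}.

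\begin{corollary}
\label{cor:top}
There is an algorithm that takes descriptions of two closed connected topological $4$-manifolds with finite fundamental groups, and decides whether the manifolds are homeomorphic.
\end{corollary}

The proof also settles the stable problem in the PL category.

\begin{corollary}
\label{cor:stable}
For $X$ and $Y$ as in Theorem~\ref{thm:main}, it is decidable whether $X_k\cong_{\PL}Y_k$ for some $k$.
\end{corollary}

\section{Elementary isometries}
\label{sec:elementary}

\begin{definition}
Let $(a,b)$ be a hyperbolic pair in $\pi_2(N)$. We associate to it the following $\Lambda$-linear maps, where $x$ ranges over $(a,b)^\perp$.
\begin{enumerate}[label=(\roman*)]
\item The \emph{flip}: $a\mapsto b$, $b\mapsto a$, $x\mapsto x$.
\item For $u\in\pm\pi$, the \emph{scaling}: $a\mapsto ua$, $b\mapsto\bar u^{-1}b$, $x\mapsto x$.
\item For each hyperbolic pair $(a',b)$, the \emph{shear}: $a\mapsto a'$, $b\mapsto b$, $x\mapsto x-\lambda(x,a')b$.
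\end{enumerate}
Let $E(N)$ be the group generated by these maps, for all hyperbolic pairs. Extension by the identity gives inclusions $E(N_k)\le E(N_{k+1})$, and we put $E_\infty(N)=\bigcup_kE(N_k)$.
\end{definition}

We record two kinds of elements of $E(N)$.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} Let $(a_i,b_i)_{i\le k}$ and $(a'_i,b_i)_{i\le k}$ be frames. There is a unique $\lambda$-preserving map that takes the first frame to the second and moves each $x$ orthogonal to the first frame by an element of $\langle b_1,\dots,b_k\rangle$. It sends $x$ to $x-\sum_i\lambda(x,a'_i)b_i$, and it lies in $E(N)$. Indeed, the shear taking $a_1$ to $a'_1$ fixes every $b_i$, and one continues by induction in $(a'_1,b_1)^\perp$.
\item\label{E2} For a frame $(a_i,b_i)$ and $r\in\Lambda$, the shear taking $a_2$ to $a_2-\bar ra_1$ sends $b_1$ to $b_1+rb_2$. Hence a change of the basis $(b_i)$ by elementary matrices and units in $\pm\pi$, together with the dual change of $(a_i)$, lies in $E(N)$. In particular, $E(N)$ contains the \emph{swap} $\sigma_{uv}$, which exchanges two orthogonal hyperbolic pairs $u$ and $v$ and fixes their orthogonal complement.
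\end{enumerate}

\subsection{Realisation by homeomorphisms}

\begin{lemma}
\label{lem:destabilise}
Suppose that lifted homeomorphisms $U_k\to N$ and $U'_k\to N$ take the standard frames to $(a_i,b_i)$ and $(a'_i,b_i)$. Then some lifted homeomorphism $U\to U'$ is compatible with the identifications of the deck groups and induces $x\mapsto x-\sum_i\lambda(x,a'_i)b_i$ on $\pi_2$.
\end{lemma}

\begin{proof}
Glue $T_k(U)$ to $T_k(U')$ along $N$, after interchanging the two factors in each summand of $U'_k$. The spheres that bound balls are then the $b_i$ on one side and the $a'_i$ on the other. Since $\lambda(a'_i,b_j)=\delta_{ij}$, the result is an $s$-cobordism from $U$ to $U'$. Its second homotopy group is $\pi_2(N)/\langle b_i,a'_i\rangle$, so it induces the stated map. Now apply \ref{T2}.
\end{proof}

\begin{lemma}
\label{lem:realise}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
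\item Every element of $E(N)$ is induced by a lifted self-homeomorphism of $N$. In particular, $E(N)$ is a normal subgroup of $\Gamma(N)$.
\item If a lifted homeomorphism $X_k\to Y_k$ takes the standard frame to the standard frame, then its restriction to $\pi_2(X)$ is induced by a lifted homeomorphism $X\to Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \ref{T1}, a hyperbolic pair comes from an $S^2\times S^2$ summand. Its flip is induced by interchanging the factors. Its scalings are induced by sliding the summand around a loop and reflecting factors. For a shear, apply \ref{T1} to both pairs, and stabilise the homeomorphism given by Lemma~\ref{lem:destabilise}. Homeomorphisms preserve $\wt\mu$, so $E(N)\le\Gamma(N)$. It is normal because $\Gamma(N)$ permutes the hyperbolic pairs. Part (ii) is Lemma~\ref{lem:destabilise} with $a'_i=a_i$.
\end{proof}

\subsection{Stability}

\begin{lemma}
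\label{lem:neighbour}
If $k>16|\pi|$, then any four hyperbolic pairs in $\pi_2(N_k)$ are orthogonal to a common hyperbolic pair.
\end{lemma}

\begin{proof}
Pairing with the eight given vectors defines an additive map $\theta$ from the $\Z$-span of the standard frame to $\Lambda^8\cong\Z^m$, where $m=8|\pi|$. Change the basis $(a_i)$ by an element of $\GL_k(\Z)$, and $(b_i)$ dually, so that $\theta(a_i)=0$ for $i\le k-m$. Then change the first $k-m$ pairs in the same way, so that also $\theta(b_i)=0$ for $i\le k-2m$. The new pair $(a_1,b_1)$ is as required.
\end{proof}

\begin{lemma}
\label{lem:generators}
If $k>16|\pi|$, then $E(N_k)$ is the normal closure in $\Gamma(N_k)$ of a finite set, which can be computed when $N$ is triangulated. Moreover, $E(N_{k+1})$ is the normal closure of $E(N_k)$ in $\Gamma(N_{k+1})$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:neighbour}, any hyperbolic pair can be taken to any other by two swaps. So $E(N_k)$ is normally generated by the flip, the scalings and the shears of the single pair $(a_1,b_1)$.

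These shears form a group. Each has the form $a_1\mapsto a_1+v+cb_1$, where $v\in(a_1,b_1)^\perp$ and $c\in\Lambda$ satisfy
\[
\lambda(v,v)+c+\bar c=0,\qquad\wt\mu(v)+\bar c=0.
\]
Sending a shear to $v$ is a homomorphism. Its image is the subgroup of classes with $v\cdot v$ even, and its kernel is generated by the shears with $v=0$ and $c=g-\bar g$ for $g\in\pi$. This gives a computable finite generating set.

In $N_{k+1}$, the shears of $(a_1,b_1)$ are generated by those of $N_k$ and those with $v\in\langle a_{k+1},b_{k+1}\rangle$. A swap conjugates the latter to shears with $v\in\langle a_k,b_k\rangle$. This proves the last assertion.
\end{proof}

\begin{proposition}
\label{prop:stability}
If $k>16|\pi|$, then $\Gamma(N_k)\cap E_\infty(N)=E(N_k)$.
\end{proposition}

\begin{proof}
By induction it suffices to show that $\Gamma(N_k)\cap E(N_{k+1})=E(N_k)$. Let $\mathcal H$ be the simplicial complex whose vertices are the hyperbolic pairs in $\pi_2(N_{k+1})$ and whose simplices are the sets of mutually orthogonal pairs. By Lemma~\ref{lem:neighbour}, $\mathcal H$ is connected. It is also simply connected: a loop of length at most four lies in the star of a vertex, and in a longer loop three consecutive edges can be replaced by two, using a common neighbour of their four vertices.

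Let $u_0=(a_{k+1},b_{k+1})$. Its stabiliser in $\Gamma(N_{k+1})$ is $\Gamma(N_k)$. For an edge path $p=(u_0,\dots,u_n)$, put
\[
\tau_p=\sigma_{u_{n-1}u_n}\cdots\sigma_{u_0u_1},
\]
so that $\tau_p(u_0)=u_n$. Backtracking does not change $\tau_p$. For a triangle $\{u,v,z\}$ we have $\sigma_{zv}\sigma_{uz}=\sigma_{uv}\sigma_{vz}$. Hence replacing an edge $(u,v)$ of $p$ by $(u,z,v)$ multiplies $\tau_p$ on the right by $\tau_q^{-1}\sigma_{vz}\tau_q$, where $q$ is the part of $p$ from $u_0$ to $u$. This element is the swap of two pairs orthogonal to $u_0$, so it lies in $E(N_k)$. Since $\mathcal H$ is simply connected, the coset $\tau_pE(N_k)$ depends only on the endpoint of $p$.

We can therefore define
\[
\rho\colon\Gamma(N_{k+1})\longrightarrow\Gamma(N_k)/E(N_k),
\qquad
\rho(\gamma)=\tau_p^{-1}\gamma\,E(N_k),
\]
where $p$ is any path from $u_0$ to $\gamma u_0$. If $q$ runs from $u_0$ to $\delta u_0$, then $p$ followed by $\gamma q$ runs to $\gamma\delta u_0$, and its product of swaps is $\gamma\tau_q\gamma^{-1}\tau_p$. Thus $\rho(\gamma\delta)=\rho(\gamma)\rho(\delta)$. On $\Gamma(N_k)$ the homomorphism $\rho$ is the quotient map. It kills $E(N_k)$, and hence kills $E(N_{k+1})$ by Lemma~\ref{lem:generators}. The claim follows.
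\end{proof}

\section{The arithmetic input}
\label{sec:arithmetic}

Throughout this section, $N$ is triangulated and $k>16|\pi|$. We abbreviate $\Gamma=\Gamma(N_k)$, $\Gamma^+=\Gamma^+(N_k)$ and $E=E(N_k)$. We need relations for $\Gamma$ as well as generators. These come from classical reduction theory, and we include the argument.

\begin{lemma}
\label{lem:presentation}
A finite presentation of $\Gamma$, with generators given as matrices, can be computed.
\end{lemma}

\begin{proof}
By the Reidemeister--Schreier method it is enough to treat $\Gamma^+$. Identify $\pi_2(N_k)$ with $\Z^n$. Let $S$ be the matrix of the integral intersection form, and let $R_g$ be the matrix of $g\in\pi$. Then $\Gamma^+$ consists of the elements of $\GL_n(\Z)$ that preserve $S$ and commute with every $R_g$.

Let $\mathcal P$ be the space of positive definite symmetric real matrices, and put
\[
D=\{q\in\mathcal P: Sq^{-1}S=q,\ R_g^TqR_g=q\text{ for all }g\in\pi\}.
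\]
Since $R_g^TSR_g=\pm S$, the involution $q\mapsto Sq^{-1}S$ commutes with the action of $\pi$. So $D$ is the fixed set of a finite group of isometries of the nonpositively curved space $\mathcal P$. It is therefore nonempty and contractible. It is also semialgebraic and invariant under $\Gamma^+$.

Let $\mathcal M\subset\mathcal P$ be the closed Minkowski reduction domain, and for $\alpha\in\GL_n(\Z)$ put $\mathcal M_\alpha=\{q:\alpha^Tq\alpha\in\mathcal M\}$. These sets form a locally finite cover of $\mathcal P$. The domain $\mathcal M$ is defined by finitely many linear inequalities, and only finitely many $\mathcal M_\alpha$ meet it. Both finite lists are given by effective bounds \cite[Chapter~12]{Cassels}.

Call $(\alpha^TS\alpha,(\alpha^{-1}R_g\alpha)_{g\in\pi})$ the \emph{type} of $\alpha$. Two matrices have the same type if and only if they lie in the same coset $\Gamma^+\alpha$. Only finitely many types occur among the $\alpha$ with $D\cap\mathcal M_\alpha\ne\emptyset$. Indeed, for such $\alpha$ each $\alpha^{-1}R_g\alpha$ fixes a point of $\mathcal M$, so it lies in a finite set. Also $S'=\alpha^TS\alpha$ is a unimodular integral form with $S'q^{-1}S'=q$ for some $q\in\mathcal M$, and Siegel \cite{Siegel} proved that there are only finitely many such forms.

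Form a $2$-complex with one vertex for each pair consisting of a matrix $\alpha$ and a component of $D\cap\mathcal M_\alpha$. Add an edge or a triangle for each ordered pair or triple of distinct vertices whose components have a common point. This is the nerve of a locally finite cover of a contractible space by closed connected semialgebraic sets, so it is connected and simply connected. The group $\Gamma^+$ acts freely on it, with finite quotient.

Components and intersections of semialgebraic sets can be computed \cite{BPR}. We can therefore construct the quotient by starting at one vertex and visiting neighbours until no new orbit of vertices appears. Its fundamental group is $\Gamma^+$, and lifting edge loops gives the matrices of the generators.
\end{proof}

\begin{lemma}
\label{lem:virtually-abelian}
The group $\Gamma/E$ is virtually abelian.
\end{lemma}

\begin{proof}
The group $\Gamma$ is arithmetic in the algebraic group $G$ of automorphisms of the nonsingular Hermitian $\Q\pi$-module $\pi_2(N_k)\otimes\Q$. As an algebra with involution, $\Q\pi$ is a product of factors, each of which is either simple or a pair of simple algebras exchanged by the involution. Accordingly $G$ is a product of classical groups. For each factor, let $G_i$ be the derived group of the identity component. Because the module contains $k\ge3$ hyperbolic planes, $G_i$ is almost $\Q$-simple and has $\Q$-rank at least $k$. Put $\Gamma_i=\Gamma\cap G_i$. The $\Gamma_i$ and an abelian subgroup commuting with them generate a subgroup of finite index in $\Gamma$.

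Let $\sigma\in E$ be a swap. It is not a scalar on any factor, and $\Gamma_i$ is Zariski dense in $G_i$. So some commutator in $[\sigma,\Gamma_i]\subset E\cap\Gamma_i$ is not central. By Margulis' normal subgroup theorem \cite[Chapter~IV]{Margulis}, a normal subgroup of $\Gamma_i$ is central or has finite index. Thus each $\Gamma_i$ has finite image in $\Gamma/E$, and the lemma follows.
\end{proof}

\begin{proposition}
\label{prop:orbit}
Given $N$, an integer $k>16|\pi|$, and two finite tuples $u$ and $v$ in $\pi_2(N_k)$, it is decidable whether $v\in E(N_k)\,u$.
\end{proposition}

\begin{proof}
Use \ref{A3} to find $\gamma\in\Gamma$ with $\gamma u=v$. If there is none, the answer is no. Otherwise use \ref{A3} again to find generators of the stabiliser $\Gamma_u$. Then $v\in Eu$ if and only if the image of $\gamma$ in $\Gamma/E$ lies in the image of $\Gamma_u$.

Lemmas~\ref{lem:generators} and~\ref{lem:presentation} give a finite presentation of $\Gamma/E$, and a search expresses any given matrix in $\Gamma$ as a word in the generators. By Lemma~\ref{lem:virtually-abelian}, every subgroup of $\Gamma/E$ is an intersection of subgroups of finite index. So we search in parallel for a derivation of membership and for a finite quotient in which membership fails. Exactly one of the two searches terminates.
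\end{proof}

\section{From cobordisms to isometries}
\label{sec:cobordisms}

\begin{lemma}
\label{lem:normal-form}
Let $W$ be a compact PL cobordism between $4$-manifolds $X$ and $Y$ such that both inclusions induce isomorphisms on $\pi_1$. Suppose that $\wt X$, $\wt Y$ and $\wt W$ are all spin or all non-spin. Then $W\cong_{\PL}T_j(X)\cup_fT_k(Y)$, relative to the boundary, for some PL homeomorphism $f\colon X_j\to Y_k$. If $\chi(X)=\chi(Y)$, then $j=k$.
\end{lemma}

\begin{proof}
Handle trading \cite{Wall71} gives a decomposition of $W$ with only $2$- and $3$-handles. The attaching circles of the $2$-handles are null-homotopic in $X$, so they are isotopic to standard circles. If $\wt W$ is spin, their framings are untwisted. If $\wt X$ is not spin, a twisted framing can be untwisted by isotoping the circle across an immersed sphere of odd self-intersection. Thus the $2$-handles form $T_j(X)$. The same argument applies from the other end.
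\end{proof}

A lift of $f\colon X_k\to Y_k$ glues the universal covers of $T_k(X)$ and $T_k(Y)$ to form a universal cover of $W_f$. We use this cover to compare $\pi_2(X)$ with $\pi_2(Y)$.

\begin{lemma}
\label{lem:s-cobordism}
Let $f\colon X_k\to Y_k$ be a lifted PL homeomorphism such that $W_f$ is an $s$-cobordism, and let $\phi\colon\pi_2(X)\to\pi_2(Y)$ be the isomorphism induced by $W_f$. Then $f_*^{-1}\circ(\phi\oplus\id)\in E_\infty(X)$.
\end{lemma}

\begin{proof}
Put $\Phi=f_*^{-1}\circ(\phi\oplus\id)$. Let $h=(a_i,b_i)$ be the standard frame of $X_k$, and let $h'=(a'_i,b'_i)=\Phi(h)$. Since $\pi_2(W_f)=\pi_2(X_k)/\langle b_i,b'_i\rangle$, the map $\Phi$ sends $x\in h^\perp$ to the unique element of $h'^\perp$ that is congruent to $x$ modulo $\langle b_i,b'_i\rangle$.

The matrix $(\lambda(b'_i,b_j))$ is the boundary map of the handle chain complex of $(W_f,X)$, so it is invertible and has trivial Whitehead torsion. Adding a cancelling pair of handles stabilises this matrix, and replaces $\Phi$ by its sum with a flip. We may thus assume that the matrix is a product of elementary matrices and diagonal matrices with entries in $\pm\pi$. By \ref{E2}, after composing $\Phi$ with an element of $E(X_k)$ we may assume that $\lambda(b'_i,b_j)=\delta_{ij}$.

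Now $(b'_i,b_i)$ is a frame. Use \ref{E1} to take $(a_i,b_i)$ to $(b'_i,b_i)$, then use flips to reach $(b_i,b'_i)$, and then use \ref{E1} again to reach $(a'_i,b'_i)$. The composite lies in $E(X_k)$ and takes $h$ to $h'$. It moves each $x\in h^\perp$ by an element of $\langle b_i,b'_i\rangle$. Hence it equals $\Phi$.
\end{proof}

\begin{lemma}
\label{lem:torus}
Let $g$ be a PL self-homeomorphism of $N$ whose mapping torus bounds a compact connected PL $6$-manifold $Z$. Suppose that $\pi_1(N)\to\pi_1(Z)$ is an isomorphism, and that $\wt Z$ is spin if $\wt N$ is spin. Then $g$ has an orientation-preserving lift for which $g_*\in E_\infty(N)$.
\end{lemma}

\begin{proof}
The boundary of $\wt Z$ is the mapping torus of a lift of $g$ that commutes with the deck group. This lift preserves orientation because $\wt Z$ is orientable. Cut $\partial Z$ along two fibres $N^-$ and $N^+$ into product cobordisms $V_0$ and $V_1$. They induce isomorphisms $\phi_0,\phi_1\colon\pi_2(N^-)\to\pi_2(N^+)$ with $\phi_1^{-1}\phi_0=g_*$.

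Regard $Z$ as a cobordism, relative to the boundary, from $V_0$ to $V_1$. By handle trading it has only handles of indices $2$, $3$ and $4$. As in Lemma~\ref{lem:normal-form}, the effect of each $2$-handle on $V_0$, and of each dual $2$-handle on $V_1$, is connected sum with $S^2\times S^3$. The same effect is achieved by surgery on a trivial $2$-sphere, and the inverse of a surgery on a $2$-sphere in a $5$-manifold is again such a surgery. So $V_1$ is obtained from $V_0$ by surgeries on $2$-spheres, compatibly with the universal covers. By general position, the spheres can all be taken to lie in $V_0$ and to be disjoint. Suppose that there are $r$ of them.

Join their neighbourhoods $S^2\times D^3$ by tubes to a collar of $N^-$. This gives a decomposition $V_0=T_r(N^-)\cup C$, and $\pi_1(C)\cong\pi$ by general position. Surgery replaces each $S^2\times D^3$ by $D^3\times S^2$. Hence $V_1=T_r(N^-)\cup_tC$, where $t$ is a self-homeomorphism of $N^-_r$ that interchanges the factors in each summand. In particular $t_*\in E(N^-_r)$.

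Apply Lemma~\ref{lem:normal-form} to $C$. We obtain a lifted PL homeomorphism $f\colon N^-_{r+j}\to N^+_{r+j}$ with $V_0=W_f$ and $V_1=W_{f\circ t}$. By Lemma~\ref{lem:s-cobordism}, both $f_*^{-1}\phi_0$ and $t_*^{-1}f_*^{-1}\phi_1$ lie in $E_\infty(N)$. Therefore so does $\phi_1^{-1}\phi_0=g_*$.
\end{proof}

\section{A finite list of stable PL homeomorphisms}
\label{sec:list}

Call two lifted homeomorphisms $f\colon X_j\to Y_j$ and $f'\colon X_k\to Y_k$ \emph{equivalent} if, after stabilisation, $(f'_*)^{-1}f_*\in E_\infty(X)$. The aim of this section is the following.

\begin{proposition}
\label{prop:list}
There is an algorithm that takes triangulated $4$-manifolds $X$ and $Y$ and returns an integer $k$ and a finite, possibly empty, set $\mathcal F$ of lifted PL homeomorphisms $X_k\to Y_k$ with the following property. For every $j$, every lifted PL homeomorphism $X_j\to Y_j$ is equivalent to a member of $\mathcal F$.
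\end{proposition}

The cover $\wt X$ is spin if and only if its intersection form is even. If $\chi(X)\ne\chi(Y)$, or if exactly one of $\wt X$ and $\wt Y$ is spin, we return the empty set. We assume from now on that neither is the case.

\subsection{A finite model for the normal $1$-type}
The groups $\pi_i(\BPL)$ for $i=2,3,4,5$ are $\Z/2$, $0$, $\Z$ and $0$.

\begin{lemma}
\label{lem:model}
One can construct a compact PL $16$-manifold $B$ containing $X\times D^{12}$ such that $\pi_1(X)\to\pi_1(B)$ is an isomorphism, and the stable tangent map $\tau\colon B\to\BPL$ is injective on $\pi_2$ and bijective on $\pi_3$, $\pi_4$ and $\pi_5$. Moreover, $\pi_2(B)=0$ if $\wt X$ is spin, and $\pi_2(B)=\Z/2$ otherwise.
\end{lemma}

\begin{proof}
Let $B_0$ be the boundary connected sum of $X\times D^{12}$ with a fixed $D^{12}$-bundle over $S^4$ whose stable class generates $\pi_4(\BPL)$. A manifold with the required properties is obtained from $B_0$ by attaching handles of indices $3,4,5,6$ in turn, so as to kill the kernel of $\tau_*$ on $\pi_2,\pi_3,\pi_4,\pi_5$. These kernels are finitely generated because $\pi$ is finite, and their elements are represented by embedded spheres in the boundary with trivial normal bundles.

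To find such a manifold, enumerate all ways of attaching handles of indices $3,\dots,6$ to $B_0$. Apply \ref{A1} to the universal cover of each result $B$, and stop when $\pi_2(B)$ is as stated, $\pi_3(B)=\pi_5(B)=0$, and $\pi_4(B)\cong\Z$. The map $\tau_*$ is onto in degree four, and in degree two if $\wt X$ is not spin, because this already holds on $B_0$. So $\tau_*$ is as required.
\end{proof}

Regard $\tau$ as a fibration with fibre $F$. The exact homotopy sequence gives
\begin{equation}
\label{eq:fibre}
\pi_2(F)=\pi_3(F)=\pi_4(F)=0.
\end{equation}
A \emph{$B$-structure} on a PL manifold $V$ is a lift of its stable tangent map along $\tau$. For $\dim V=4,5,6$, a \emph{framed embedding} of $V$ is a proper PL embedding
\[
V\times D^{12}\longrightarrow B\times I^{\dim V-4}
\]
that avoids $\partial B\times I^{\dim V-4}$. It determines a $B$-structure. Conversely, in this range of dimensions every $B$-structure is realised by a framed embedding, extending any given one on the boundary, by immersion theory \cite{HP} and general position. We give $X$ the framed embedding of Lemma~\ref{lem:model}.

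\begin{lemma}
\label{lem:Y-list}
One can compute finitely many framed embeddings of $Y$, each inducing an isomorphism on $\pi_1$, such that every $B$-structure on $Y$ inducing an isomorphism on $\pi_1$ is homotopic to one of them.
\end{lemma}

\begin{proof}
Choose a handle decomposition of $Y$ with one $0$-handle. By \eqref{eq:fibre}, a $B$-structure is determined up to homotopy by its restriction to the $0$- and $1$-handles. Such a restriction extends to $Y$ as soon as it extends over the $2$-handles.

Up to isotopy, an embedding of the thickened $0$- and $1$-handles is specified by an orientation of the $0$-handle and, for each $1$-handle, an element of $\pi_1(B)$ and one of two framings. List these finitely many embeddings, and keep those that induce a well-defined isomorphism $\pi_1(Y)\to\pi_1(B)$.

Each $2$-handle now gives a framed null-homotopic circle in $B$, and we must decide whether the framing extends over some spanning disc. If $\pi_2(B)=\Z/2$, it always does. If $\pi_2(B)=0$, exactly one of the two framings of the circle extends, and a parallel search determines which. Whenever all the framings extend, we search for an extension to a framed embedding of $Y$.
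\end{proof}

\subsection{Enumerating bordism classes}
Put
\[
\Omega=[\Sigma(B/\partial B),S^{12}].
\]
This group can be computed by \ref{A2}. It is finite. Indeed, its rank is the dimension of $H^{11}(B,\partial B;\Q)$, which by duality and transfer is at most the dimension of $H_5(\wt B;\Q)$. The latter vanishes because $\pi_4(\wt B)$ is the only infinite homotopy group in degrees at most five.

\begin{proof}[Proof of Proposition~\ref{prop:list}]
Consider each framed embedding of $Y$ from Lemma~\ref{lem:Y-list} in turn. We use the Pontryagin--Thom construction with PL transversality \cite{BRS}. The framed embeddings of $X$ and $Y$ give collapse maps $B/\partial B\to S^{12}$. These are homotopic if and only if there is a framed cobordism from $X$ to $Y$ in $B\times I$, and \ref{A2} decides whether this is so. If it is not, discard this embedding of $Y$.

Otherwise the framed cobordisms from $X$ to $Y$, taken up to framed bordism relative to the boundary, form a torsor under $\Omega$. The difference between two of them is the class of the collapse map of their union, so it can be computed by \ref{A2}.

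Each of these $|\Omega|$ classes contains a cobordism of the form $W_f$, with $f$ a PL homeomorphism. To see this, take any representative $W$, and perform surgeries on points and circles to make $W$ connected and $\pi_1(W)\to\pi_1(B)$ an isomorphism. If $\wt X$ is spin, then $\wt B$ is $2$-connected, so $\wt W$ is spin. Thus Lemma~\ref{lem:normal-form} applies.

Now enumerate the PL homeomorphisms $f\colon X_j\to Y_j$, for all $j$, together with the framed embeddings of $W_f$ that extend the given ones on $X$ and $Y$. Stop when all $|\Omega|$ classes have been found. Stabilise the homeomorphisms found, over all the embeddings of $Y$, to a common level $k$, and let $\mathcal F$ consist of all their orientation-preserving lifts.

It remains to check the stated property. Let $f\colon X_j\to Y_j$ be a lifted PL homeomorphism. The $B$-structure on $X$ extends over $T_j(X)$, since the tangent bundle is trivial on the added $2$-spheres. It then extends over the $3$-handles of $W_f$, since $\pi_2(F)=0$. After a homotopy, its restriction to $Y$ is one of those in Lemma~\ref{lem:Y-list}. Hence $W_f$ is framed bordant, relative to the boundary, to $W_{f'}$ for one of the homeomorphisms $f'$ that were found. Connected sum with $S^2\times S^3$ does not change the bordism class, so we may stabilise $f$ and $f'$ to a common level $l$.

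We now have a $6$-manifold with a $B$-structure and with boundary $W_f\cup W_{f'}$. This boundary contains the two copies of $T_l(X)$ glued along $X$, and the two copies of $T_l(Y)$ glued along $Y$. Attach $T_l(X)\times I$ and $T_l(Y)\times I$ along these subsets. Up to homotopy only $3$-cells are added, so the $B$-structure extends. The boundary of the resulting manifold $Z$ is the mapping torus of $(f')^{-1}f\colon X_l\to X_l$.

By surgeries on points and circles, make $Z$ connected and $\pi_1(Z)\to\pi_1(B)$ an isomorphism. Then $\wt Z$ is spin if $\wt X$ is. By Lemma~\ref{lem:torus}, the stabilised map $f'$ has an orientation-preserving lift with $(f'_*)^{-1}f_*\in E_\infty(X)$. On $\pi_2$, this lift differs from the stabilisation of a member of $\mathcal F$ only by scalings of the added hyperbolic pairs. So $f$ is equivalent to that member.
\end{proof}

\section{From homeomorphisms to PL homeomorphisms}
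\label{sec:slides}

Let $\phi\colon X\to Y$ be a homeomorphism of PL $4$-manifolds. Its mapping cylinder is a topological $5$-manifold with a PL structure on the boundary. The Kirby--Siebenmann obstruction to extending this structure is the \emph{Casson--Sullivan invariant}
\[
\CS(\phi)\in H^4(X\times I,X\times\partial I;\Z/2)\cong H_1(X;\Z/2).
\]
If it vanishes, then the PL structure extends \cite{KS}. The invariant is additive under composition and unchanged by stabilisation; see \cite[\S8.6]{FQ} and \cite{Galvin}.

For $g\in\pi$, let $S_g$ be the PL manifold $\cs_{11}(S^2\times S^2)$ if $w(g)=1$, and the $K3$ surface, oriented to have positive signature, if $w(g)=-1$. Put $X^g=X\cs S_g$.

\begin{lemma}
\label{lem:slide}
For each $g\in\pi$ there is a lifted homeomorphism $\sigma_g\colon X^g\to X_{11}$ with $\CS(\sigma_g)=[g]$. It induces the identity on $\pi$ and on $\pi_2(X)$, and the map $(\sigma_g)_*$ can be computed.
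\end{lemma}

\begin{proof}
Fix, once and for all, decompositions of the two intersection forms which by \ref{T3} are induced by homeomorphisms
\[
\cs_{11}(S^2\times S^2)\approx(-\EE)\cs\EE\cs_3(S^2\times S^2),
\qquad
K3\approx\EE\cs\EE\cs_3(S^2\times S^2).
\]
Decompose $S_g$ in this way, and slide its first summand around a loop in $X$ representing $g$. The slide reverses the orientation of the summand exactly when $w(g)=-1$. In both cases it ends at $X\cs(-\EE)\cs\EE\cs_3(S^2\times S^2)$, which we identify with $X_{11}$. This defines $\sigma_g$. On $\pi_2$, the slide multiplies the first $E_8$ summand by $g$ and fixes the other summands, so $(\sigma_g)_*$ is explicit.

The part of the mapping cylinder coming from the slide has a PL structure outside the tracks of the two $E_8$ summands. Each track carries the nonzero Kirby--Siebenmann invariant of $\EE$. The two identifications at the ends are PL outside simply connected regions. So $\CS(\sigma_g)$ is represented by the two tracks, joined up inside these regions. One track goes around $g$ and the other is vertical, so $\CS(\sigma_g)=[g]$.
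\end{proof}

\begin{proposition}
\label{prop:to-PL}
For every lifted homeomorphism $\phi\colon X\to Y$ of PL $4$-manifolds, there is a $g\in\pi$ such that $(\phi\cs\id)\circ\sigma_g\colon X^g\to Y_{11}$ is equivalent to a lifted PL homeomorphism between stabilisations of $X^g$ and $Y_{11}$.
\end{proposition}

\begin{proof}
Choose $g$ with $[g]=\CS(\phi)$, and put $\psi=(\phi\cs\id)\circ\sigma_g$. Then $\CS(\psi)=0$, so the mapping cylinder of $\psi$ has a PL structure extending the one on its boundary. It is an $s$-cobordism by the topological invariance of Whitehead torsion \cite{Chapman}, and it induces $\psi_*$. By Lemma~\ref{lem:normal-form} it has the form $W_f$ for a PL homeomorphism $f$, which we lift using the cover of the cylinder. Lemma~\ref{lem:s-cobordism} says that $f$ is equivalent to $\psi$.
\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

Write $x=(x_1,\dots,x_r)$ and $y=(y_1,\dots,y_r)$. Compute the deck group $\pi$ of $X$, and carry out the following steps for each $g\in\pi$.
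\begin{enumerate}[label=(\arabic*)]
\item Triangulate $X^g$ and $Y_{11}$, and compute the frame $h^g=(\sigma_g)_*^{-1}(s_{11})$ in $\pi_2(X^g)$.
\item Apply Proposition~\ref{prop:list} to $X^g$ and $Y_{11}$. This gives a finite set $\mathcal F_g$ of lifted PL homeomorphisms $X^g_k\to Y_{11+k}$. Stabilise so that $k>16|\pi|$.
\item Form the tuples
\[
u^g=(x,h^g,s_k)\ \text{ in }\pi_2(X^g_k),
\qquad
v=(y,s_{11+k})\ \text{ in }\pi_2(Y_{11+k}).
\]
For each $f\in\mathcal F_g$, use Proposition~\ref{prop:orbit} to decide whether $f_*^{-1}(v)\in E(X^g_k)\,u^g$.
\end{enumerate}
The algorithm accepts if and only if one of the tests in step (3) succeeds. It always terminates, and we show that it is correct.

Suppose that it accepts, so that $f_*(e(u^g))=v$ for some $g$, some $f\in\mathcal F_g$ and some $e\in E(X^g_k)$. By Lemma~\ref{lem:realise}(i), $e$ is induced by a lifted self-homeomorphism $\eta$ of $X^g_k$. The composite
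\[
f\circ\eta\circ\sigma_g^{-1}\colon X_{11+k}\longrightarrow Y_{11+k}
\]
takes the standard frame to the standard frame and takes $x$ to $y$. By Lemma~\ref{lem:realise}(ii), some lifted homeomorphism $X\to Y$ takes $x$ to $y$.

Conversely, suppose that $\phi\colon X\to Y$ is a lifted homeomorphism with $\phi_*(x)=y$. Choose $g$ as in Proposition~\ref{prop:to-PL}, and put $\psi=(\phi\cs\id)\circ\sigma_g$. By Propositions~\ref{prop:to-PL} and~\ref{prop:list}, $\psi$ is equivalent to some $f\in\mathcal F_g$. Stabilise $\psi$ to level $k$, and put $e=f_*^{-1}\psi_*$. Then
\[
e\in\Gamma(X^g_k)\cap E_\infty(X^g)=E(X^g_k)
\]
by Proposition~\ref{prop:stability}. Since $\psi_*(u^g)=v$, we have $e(u^g)=f_*^{-1}(v)$. So the algorithm accepts.

This proves the second assertion of Theorem~\ref{thm:main}. The first follows by taking $r=0$ and trying both orientations of $\wt Y$.\qed

\begin{proof}[Proof of Corollary~\ref{cor:top}]
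Let $(N,h)$ and $(N',h')$ describe $X$ and $Y$. The summand $\EE$ occurs in a description exactly when the Kirby--Siebenmann invariant of the described manifold is nonzero. If it occurs in only one of the two, the answer is no. Otherwise, stabilise so that both descriptions use the same manifold $S$.

A lifted homeomorphism $X\to Y$ gives a lifted homeomorphism $N\to N'$ taking $h$ to $h'$. Conversely, suppose that the latter exists. If $S$ has an $\EE$ summand, take the connected sum of both sides with $-\EE$, and identify $\EE\cs(-\EE)$ with $\cs_8(S^2\times S^2)$ using \ref{T3}. In either case we obtain a lifted homeomorphism between stabilisations of $X$ and $Y$ that matches the standard frames. Lemma~\ref{lem:realise}(ii) then gives a lifted homeomorphism $X\to Y$. So Theorem~\ref{thm:main} decides whether a lifted homeomorphism $X\to Y$ exists.

It remains to repeat the test with the opposite orientation of $\wt Y$, for which we need a description. Reverse the orientation of $\wt N'$ and negate the classes $b_i$. If $S$ has an $\EE$ summand, this has now become $-\EE$. In that case also take the connected sum with $K3$, and use a fixed isometry realising $(-\EE)\cs K3\approx\EE\cs_{11}(S^2\times S^2)$.
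\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stable}]
Apply Proposition~\ref{prop:list} with both orientations of $\wt Y$, and check whether either list is nonempty.
\end{proof}

\section{Remarks on the PL category and on infinite groups}
\label{sec:remarks}

The proof leaves the PL category in two ways. The maps $\sigma_g$ need not be PL, and Lemma~\ref{lem:realise} rests on the topological results \ref{T1} and \ref{T2}. The second use cannot be avoided: an exotic pair of simply connected PL $4$-manifolds passes every test in Section~\ref{sec:proof}. We therefore obtain no algorithm for PL homeomorphism, even for trivial fundamental group. Theorem~\ref{thm:main} shows that, for finite fundamental groups, any failure of decidability in the PL category would have to come from telling apart manifolds that are homeomorphic.

Finiteness of $\pi$ is used at every stage. It makes $\pi_2$ a lattice, so that Lemma~\ref{lem:neighbour} is a matter of counting and $\Gamma$ is an arithmetic group. It also allows the homotopy groups of $B$ to be computed, and it makes the set of bordism classes finite. For $\pi=\Z$ the results \ref{T1} and \ref{T2} still hold, but $\Gamma$ becomes a unitary group over $\Z[t^{\pm1}]$, and Section~\ref{sec:arithmetic} no longer applies. We do not know whether the homeomorphism problem is decidable for closed $4$-manifolds with virtually polycyclic fundamental group.

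Finally, several steps of the algorithm are searches that are only known to terminate, and we give no bound on the running time. In view of \cite{Burke}, it would be interesting to know whether the problem remains PSPACE-hard when both fundamental groups are promised to be finite.

\end{document}
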